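\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\LIS}{\mathsf{LIS}}
\newcommand{\TRLIS}{\mathit{2D\mbox{-}Range\mbox{-}LIS}}
\newcommand{\TO}{\widetilde{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\pop}{\mathrm{pop}}

\begin{document}
\title{Two Dimensional Range Longest Increasing Subsequence\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A 2D range longest increasing subsequence ($\LIS$) query restricts a sequence of $n$ numbers to a range of indices and a range of values, and asks for the $\LIS$ of what remains. Karthik C.~S.\ and Rahul answered $m$ such queries in randomized time\footnote{Throughout, $\TO$ suppresses factors polylogarithmic in the input size.} $\TO(m\sqrt n+n^{3/2})+O(k)$, where $k$ is the total output size, and asked whether near-linear time is possible. We prove two results.
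\begin{description}
\item[2D Range Queries:] After deterministic $\TO(n)$ preprocessing, the length of the $\LIS$ in any rectangle can be found in $O(\log^6 n)$ time, and the subsequence can then be listed in constant time per element. So $m$ lengths take $\TO(n+m)$ time and reporting takes $\TO(n+m)+O(k)$ time, which is optimal up to polylogarithmic factors. For $m=n$, the best previous bound for computing the lengths was $\TO(n^{3/2})$.
\item[Weighted Sequences:] With arbitrary positive weights, the running time is $(n+m)2^{O(\sqrt{\log n})}+O(k)$. For $m=n$, the best previous bound was $\TO(n^{3/2})+O(k)$.
\end{description}
The first result also removes the subpolynomial overhead from substring oracles for longest common subsequence and unit-cost edit distance. Its main ingredient is a structural lemma: the vectors of $\LIS$ lengths from different starting points to a fixed line can all be assembled from few pieces of a small number of ``landmark'' vectors.
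\end{abstract}

\section{Introduction}

Given a sequence $(a_1,\dots,a_n)$ of real numbers, let $\mP$ be the set of points $(i,a_i)$. An increasing subsequence is then a \emph{chain} of $\mP$, that is, a set of points that increases strictly in both coordinates. Range $\LIS$ problems ask for a longest chain inside each of $m$ query ranges. We write $k_q$ for the size of the output of a query $q$, and $k$ for the total over all queries.

Queries that restrict only the indices are well understood. Tiskin~\cite{Tis10} obtained the lengths in $\TO(n+m)$ time, Gawrychowski, Gorbachev, and Kociumaka~\cite{GGK25} added reporting, and Korogi~\cite{Kor26} added weights. This paper is about queries that restrict both coordinates.

\paragraph{Problem-I: Two dimensional range $\LIS$.}
In $\TRLIS$, a query $q$ is an axis-parallel rectangle. The \emph{length} version asks for the size $\LIS(\mP\cap q)$ of a longest chain in $q$, and the \emph{reporting} version asks for the chain. Karthik C.~S.\ and Rahul~\cite{KR26} introduced the problem and gave a randomized $\TO(\sqrt n\,(m+n))+O(k)$ time algorithm. Their first open problem asks for $O(n\,\mathrm{polylog}\,n+k)$ time, or for a hardness result.

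The strongest earlier bounds we know are two deterministic ones due to di Gravina and Di Gregorio~\cite{dGD26}. The first is $O((n+m+k)\log^3 n)$. It is close to optimal for reporting, but it spends $O((1+k_q)\log^3 n)$ time on a query even when only the length is wanted, and $k_q$ can be linear in $n$. The second is $\TO(n\sqrt m+m)+O(k)$, where the last term is dropped for lengths. Thus $n$ length queries still took $\TO(n^{3/2})$ time. We settle both versions up to polylogarithmic factors.

\begin{theorem}\label{thm:main}
There is a deterministic data structure, built in $\TO(n)$ time, that returns $\LIS(\mP\cap q)$ for any rectangle $q$ in $O(\log^6 n)$ worst-case time, and reports a longest chain in $q$ in $O(\log^6 n+k_q)$ time. Hence the length version of $\TRLIS$ takes $\TO(n+m)$ time, and the reporting version takes $\TO(n+m)+O(k)$ time.
\end{theorem}

We have not optimized the logarithmic factors, and the one in the preprocessing time is large.

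\paragraph{Problem-II: Weighted 2D range $\LIS$.}
Here each point $p$ has a real weight $w(p)>0$, and a query asks for a heaviest chain. The best previous exact bound was $\TO(n\sqrt m+m)+O(k)$~\cite{dGD26}.

\begin{theorem}\label{thm:weighted}
For every integer $t$ with $1\le t\le\log n$, there is a deterministic data structure, built in $\TO(2^t n^{1+1/t})$ time, that returns the weight of a heaviest chain in any rectangle in $O(2^t\log^3 n)$ time, and reports the chain in $O(k_q)$ further time. In particular, $m$ queries take $(n+m)2^{O(\sqrt{\log n})}+O(k)$ time.
\end{theorem}

The choice $t=\lceil\log\log n\rceil$ gives $n^{1+o(1)}$ preprocessing with $O(\log^4 n)$ query time. We do not reach $\TO(n)$ preprocessing for general weights.

\paragraph{Problem-III: Comparing substrings.}
Given strings $S$ and $T$, a query asks for the longest common subsequence (LCS), or the edit distance, of a substring of $S$ and a substring of $T$. With $N=|S||T|$, Charalampopoulos, Gawrychowski, Mozes, and Weimann~\cite{CGMW21} obtained $N^{1+o(1)}$ construction time together with either $N^{1+o(1)}$ space and polylogarithmic query time, or $\TO(N)$ space and $N^{o(1)}$ query time. Their result allows arbitrary edit costs. For unit costs we remove the subpolynomial factors.

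\begin{corollary}\label{cor:strings}
Let $r\le N$ be the number of pairs $(i,j)$ with $S[i]=T[j]$. Substring LCS length queries can be answered in $O(\log^6 N)$ time after $\TO(|S|+|T|+r)$ preprocessing. Substring unit-cost edit distance queries can be answered in $O(\log^6 N)$ time after $\TO(N)$ preprocessing.
\end{corollary}

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{||c|c|c||}
\hline
Problem & Previous bound~\cite{dGD26} & This paper\\ \hline\hline
2D, length & $\TO(n\sqrt m+m)$ or $\TO(n+m+k)$ & $\TO(n+m)$\\ \hline
2D, reporting & $\TO(n\sqrt m+m)+O(k)$ or $\TO(n+m+k)$ & $\TO(n+m)+O(k)$\\ \hline
Weighted 2D & $\TO(n\sqrt m+m)+O(k)$ & $(n+m)2^{O(\sqrt{\log n})}+O(k)$\\ \hline
\end{tabular}
\caption{Total time for $m$ queries. In the first row, $k$ is the sum of the answers. The trivial lower bound is $\Omega(n+m)$ for lengths and $\Omega(n+m+k)$ for reporting.}
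\end{table}

\subsection{Related Works}

\paragraph{Other range $\LIS$ problems.}
Approximate answers to rectangle queries were studied in~\cite{GJ21,dGD26}. For the colored 2D problem of~\cite{KR26}, the bound $\TO(n\sqrt m+m)+O(k)$ of~\cite{dGD26} already matches, at $m=n$, the conditional lower bound of~\cite{KR26} for combinatorial algorithms. We do not treat colors here.

\paragraph{Planar distance oracles.}
An $\LIS$ length is a longest-path distance in a planar grid with diagonal edges. Planar graphs have exact distance oracles with almost linear construction time~\cite{CGMW21,MP26}. Our grid has $\Theta(n^2)$ vertices, so applying them directly takes quadratic time. Bounds on the number of distance patterns in unweighted planar graphs~\cite{LP19,FMW26} are close in spirit to our Lemma~\ref{lem:diff}(c).

\subsection{Our first technique: Sharing profiles}

It suffices to handle rectangles that cross a fixed vertical line. Let $u$ and $v$ be the lower-left and upper-right corners. The answer is $\max_j(A_u[j]+B_v[j])$, where the \emph{profile} $A_u$ lists the optimal lengths from $u$ to each height $j$ on the line, and $B_v$ lists those from the line to $v$. We store profiles as binary trees in which equal subtrees are identified. Then $\TO(n)$ nodes suffice to assemble any profile quickly. Persistent trees of this kind go back to Schmidt~\cite{Sch98}, and were used for range $\LIS$ in~\cite{Kor26} and for three-sided queries in~\cite{dGD26}. This part is essentially known, and we include it in the form that we need.

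\subsection{Our second technique: Keeping two candidates}

Suppose a node of a profile tree is cut into $r$ pieces. A structure of size $\TO(r)$ can select, for any $v$, two pieces one of which contains the best height. This adapts the Voronoi point location method of~\cite{CGMW21}, from which we take the idea of storing the farthest point of each cell and returning two candidates. We apply it to shared tree nodes instead of pieces of a graph. If the nodes are arranged in $t$ layers, each node being cut into pieces from lower layers, a query explores $2^t$ branches. Layering by height proves Theorem~\ref{thm:weighted}.

\subsection{Our third technique: Landmarks}

Theorem~\ref{thm:main} needs only $O(\log\log n)$ layers, with $\TO(n)$ pieces in total. This is the main new step.

\paragraph{Idea-1: Few hubs or many similar profiles.}
As with the stitching elements of~\cite{KR26}, some $\TO(n/\ell)$ points, called hubs, meet an optimal chain of every query whose answer is at least $\ell$. Where a profile uses few hubs, it consists of few pieces of hub profiles. Where it uses many hubs, these hubs pay for storing a representative of each class of similar profiles. The result is a set of $\TO(n/\ell)$ landmarks such that the part of each profile with values at least $\ell$ splits into only $\TO(\ell^{3/4})$ pieces of landmark profiles.

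\paragraph{Idea-2: Greedy layering.}
If every profile currently has at most $F$ pieces, a layer made of landmarks costs $\TO(n)$ and reduces this number to $\TO(F^{3/4})$. After $O(\log\log n)$ layers it is polylogarithmic. The algorithm never computes hubs or landmarks. Their existence guarantees that a deterministic greedy rule, which prefers nodes shared by many profiles, does almost as well.

\paragraph{Organization of the paper.}
Sections~\ref{sec:first}, \ref{sec:second} and~\ref{sec:third} develop the three techniques, and Section~\ref{sec:final} derives the theorems. Section~\ref{sec:open} lists open problems.

\section{First technique: Sharing profiles}\label{sec:first}

This section and the next allow weights. We use a word RAM on which input values can be compared in constant time, and weights can be added, subtracted and compared in constant time.

Replace the values by their ranks, ranking equal values from right to left. This preserves chains and maps value ranges to rank ranges. Now $\mP$ has one point in each of the columns $1,\dots,n$ and in each of the rows $1,\dots,n$. A \emph{grid point} is an element $u=(x(u),y(u))$ of $\{0,\dots,n\}^2$, so the points of $\mP$ are grid points too. All intervals are intervals of integers.

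Fix a balanced binary tree with leaves $0,\dots,n$ and $\lambda=\lceil\log_2(n+1)\rceil+1$ levels. The ranges of its vertices are the \emph{canonical intervals}. Each index lies in at most $\lambda$ of them, and each interval has a \emph{canonical decomposition} into at most $2\lambda$ of them.

\subsection{Distances and profiles}

Let $\omega(y)$ be the total weight of the points in rows $1,\dots,y$. For grid points $u=(x,y)$ and $v=(x',y')$ with $x\le x'$, put
\[
d(u,v)=\begin{cases}
\text{the largest weight of a chain in }(x,x']\times(y,y'] & \text{if } y\le y',\\
\omega(y')-\omega(y) & \text{if } y>y'.
\end{cases}
\]
The second case is the usual convention for semi-local comparison~\cite{Tis13}. Always $d(u,v)\le\omega(y')-\omega(y)$. Increasing $y'$ increases $d$ by an amount between $0$ and the change in $\omega$, and increasing $y$ decreases $d$ by an amount between $0$ and the change in $\omega$.

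\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] If $x(u)\le x\le x(v)$, then $d(u,v)=\max_y\,\bigl(d(u,(x,y))+d((x,y),v)\bigr)$. A term with $y<y(u)$ is at most the term with $y=y(u)$, and a term with $y>y(v)$ is at most the term with $y=y(v)$.
\item[(b)] If $x\le x'$ and $y_1\le y_2$, then $d((x,y_2),(x',j))-d((x,y_1),(x',j))$ is non-decreasing in $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $y<y(u)$, the term equals $\omega(y)-\omega(y(u))+d((x,y),v)\le d((x,y(u)),v)$, which is the term for $y(u)$. The case $y>y(v)$ is symmetric. If $y(u)\le y(v)$, the identity follows by splitting and concatenating chains. Otherwise every term is at most $\omega(y(v))-\omega(y(u))$, with equality for $y=y(u)$.

(b) Let $M[y,j]=d((x,y),(x',j))$. We need the mixed differences $M[y+1,j+1]-M[y+1,j]-M[y,j+1]+M[y,j]$ to be nonnegative. For $x'=x$ we have $M[y,j]=\min(0,\omega(j)-\omega(y))$, whose mixed difference is $\omega(y+1)-\omega(y)$ if $j=y$, and $0$ otherwise. For $x'=x+1$, the point $p$ in column $x+1$ adds $w(p)$ to the entries with $y<y(p)\le j$. This changes only the mixed difference at $y=j=y(p)-1$, and makes it $0$. In general, (a) expresses $M$ as a $(\max,+)$ product of such matrices, and these products preserve nonnegativity of mixed differences~\cite[Corollary A]{Yao82}.
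\end{proof}

Until Section~\ref{sec:final}, we fix a vertical line $x=X$ and consider only queries $d(u,v)$ with $x(u)\le X\le x(v)$ and $y(u)\le y(v)$. Define the \emph{profiles}
\[
A_u[j]=d(u,(X,j)),\qquad B_v[j]=d((X,j),v)\qquad(0\le j\le n),
\]
so that $d(u,v)=\max_j(A_u[j]+B_v[j])$. A half-turn of the plane exchanges the two kinds of profile, so each statement about $A$ has a mirror image for $B$. A vector $D$ is \emph{quasi-convex} if every set $\{j:D[j]\le c\}$ is an interval, possibly empty. A pointwise maximum of quasi-convex vectors is quasi-convex.

\begin{lemma}\label{lem:diff}
Let $x(u)\le x(u')\le X$ and $D=A_u-A_{u'}$.
\begin{enumerate}
\item[(a)] $D$ is quasi-convex, and $D\ge d(u,u')$.
\item[(b)] If $y(u)\ge y(u')$, then $D$ is non-decreasing.
\item[(c)] If $j_1\le j\le j_2$, then $|D[j]|\le\max(|D[j_1]|,|D[j_2]|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $x'=x(u')$. By Lemma~\ref{lem:basic}(a), $D$ is the maximum over $y\ge y(u)$, or equally over all $y$, of the vectors $d(u,(x',y))+A_{(x',y)}-A_{u'}$. By Lemma~\ref{lem:basic}(b), such a vector is non-decreasing if $y\ge y(u')$ and non-increasing if $y\le y(u')$. For $y=y(u')$ it is the constant $d(u,u')$. This proves (a) and (b). Finally, $D$ is either monotone by (b), or nonnegative and quasi-convex by (a). Both imply (c).
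\end{proof}

\subsection{Profile trees}

A \emph{node} is a canonical interval $W$ together with a vector on $W$, taken up to an additive constant. It is stored as two pointers to its children (its restrictions to the two halves of $W$) and the difference between the first entries of the halves. A search-tree dictionary on these triples ensures that no node is stored twice. The \emph{tree} of a profile consists of its nodes for all canonical intervals. From the root and the first entry we can read any entry in $O(\log n)$ time. Note that
\begin{equation}\label{eq:share}
A_u\text{ and }A_z\text{ have the same node at }W\iff A_u-A_z\text{ is constant on }W.
\end{equation}

For a canonical interval of columns $I\subseteq(0,X]$, write $x_I=\min I-1$. The set $U$ of \emph{sources} consists of
\begin{itemize}
\item the grid points $(X,y)$ for all $y$,
\item the points $p\in\mP$ with $x(p)\le X$, and
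\item the grid points $(x_I,y(p)-1)$ for all such $I$ and all $p\in\mP$ with $x(p)\in I$.
\end{itemize}
Thus $|U|=O(n\lambda)$. Let $\N$ be the set of all nodes in the trees of sources.

\begin{lemma}\label{lem:trees}
The trees of all sources can be built in $\TO(n)$ time, and so $|\N|=\TO(n)$. Afterwards, for any grid point $u$ with $x(u)\le X$, we can compute in $O(\log^3n)$ time the tree of $A_u$, and $O(\log n)$ sources whose profiles have pointwise maximum $A_u$. Given also $j\ge y(u)$, an optimal chain for $A_u[j]$ can be listed in additional time $O(\log n)$ plus its length.
\end{lemma}
\begin{proof}
If $C'-C$ is non-decreasing, then $C'>C$ holds exactly on a suffix. We find this suffix by binary search. The tree of $\max(C,C')$ is obtained by \emph{splicing} the prefix of $C$ to the suffix of $C'$: only the $O(\log n)$ nodes that meet both parts have to be looked up or created. This takes $O(\log^2n)$ time. The profile $A_{(X,y)}[j]=\min(0,\omega(j)-\omega(y))$ is itself a splice of a shift of $\omega$ with the zero vector, so all these trees are easy to build.

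\emph{An arbitrary point $u=(x,y)$.} Let $I_1,\dots,I_r$ be the canonical decomposition of $(x,X]$, from left to right. Put $u_i=(x_{I_i},y)$ and $u_{r+1}=(X,y)$, so $u_1=u$. If the columns $I_i$ contain no point higher than $y$, then $A_{u_i}=A_{u_{i+1}}$. Otherwise let $p$ be the lowest such point, and let $z_i=(x_{I_i},y(p)-1)\in U$. A chain either starts in the columns $I_i$ or avoids them, so $A_{u_i}=\max(A_{u_{i+1}},A_{z_i})$. (For $j\le y$ both sides equal $\omega(j)-\omega(y)$.) By Lemma~\ref{lem:diff}(b), this maximum is a splice. Hence $A_u$ is the maximum of $A_{(X,y)}$ and the $A_{z_i}$, and its tree is obtained by $O(\log n)$ splices.

\emph{The sources.} Process them by decreasing $x$-coordinate. Consider a source $u=(x,y)$ with $x<X$, and let $p$ be the point in column $x+1$. The previous paragraph gives the trees of $A_{(x+1,y)}$ and $A_p$ from sources already processed. If $y(p)\le y$, then $A_u=A_{(x+1,y)}$. Otherwise $A_u=\max(A_{(x+1,y)},A_{(x,y(p)-1)})$, which is a splice, and $A_{(x,y(p)-1)}=w(p)+A_p$.

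\emph{Chains.} We follow~\cite{Kor26}. A \emph{rope} is empty, a single point, or a pair of pointers to nonempty ropes. Ropes can be concatenated in constant time and listed in linear time. For each profile we keep a second persistent tree, not entered in the dictionary, whose vertices carry ropes. The ropes on the path from the root to leaf $j$ concatenate to an optimal chain for $A_u[j]$, and to the empty chain if $j<y(u)$. A splice pushes the ropes down along one path, copying $O(\log n)$ vertices. To pass from $A_p$ to $w(p)+A_p$, we prepend $p$ at a copy of the root. This is right for $j\ge y(p)$. The other entries are never selected by the splice, because there $w(p)+A_p[j]\le\min(0,\omega(j)-\omega(y))\le A_{(x+1,y)}[j]$.
\end{proof}

We build the mirror-image structure for the profiles $B_v$ as well. Nodes created during a query are deleted when it ends.

\section{Second technique: Keeping two candidates}\label{sec:second}

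Let $\alpha\in\N$ be a node with interval $W$ and vector $C$, normalized to start with $0$. To \emph{evaluate} $\alpha$ at a grid point $v$ with $x(v)\ge X$ means to find $\max_{j\in W}(C[j]+B_v[j])$ and an index attaining it.

Suppose that $W$ is partitioned into the intervals $W_1<\dots<W_r$ of some descendants of $\alpha$. Put $\Phi_i(v)=\max_{j\in W_i}(C[j]+B_v[j])$. Up to a known constant, this is the result of evaluating the $i$th descendant. The \emph{winner} at $v$ is the smallest $i$ that maximizes $\Phi_i(v)$.

\begin{lemma}\label{lem:locator}
Using $O(r\log^2n)$ evaluations of these descendants and $\TO(r)$ further time, we can build a \emph{locator} for $\alpha$. Given $v$ and the tree of $B_v$, the locator returns in $O(\log^2n)$ time at most two indices, one of which is the winner at $v$.
\end{lemma}
\begin{proof}
We start with two observations. They also hold when only a subset of the indices competes.
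\begin{enumerate}
\item[(i)] \emph{For $i<i'$, the difference $\Phi_{i'}-\Phi_i$ is non-decreasing along each upward vertical line.} Let $v'$ lie above $v$, let $j\in W_i$ be optimal for $v'$, and let $j'\in W_{i'}$ be optimal for $v$. By Lemma~\ref{lem:basic}(b),
\[
\Phi_{i'}(v')-\Phi_{i'}(v)\ge B_{v'}[j']-B_v[j']\ge B_{v'}[j]-B_v[j]\ge\Phi_i(v')-\Phi_i(v).
\]
\item[(ii)] \emph{If $i$ wins at $v'$ and $X\le x\le x(v')$, then $i$ wins at some point of the vertical line $x$.} Let $j\in W_i$ be optimal for $v'$. By Lemma~\ref{lem:basic}(a), that line has a point $v$ with $B_{v'}[j]=B_v[j]+d(v,v')$, and $B_{v'}\ge B_v+d(v,v')$ everywhere. So $\Phi_{i'}(v)\le\Phi_{i'}(v')-d(v,v')$ for all $i'$, with equality for $i'=i$.
\end{enumerate}
Call $i$ \emph{alive} on a vertical line if it wins somewhere on it. Let $\tau_i$ be the last line on which $i$ is alive, or $X-1$ if there is none. By (ii), the indices alive on line $x$ are those with $\tau_i\ge x$.

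\emph{Computing the $\tau_i$.} Keep an ordered list, initially $1,\dots,r$. A listed index \emph{fails} on a line if it is not alive there when it competes only with its neighbors in the list. By (i), one binary search tests this. By (ii), a second binary search finds the first line on which the index fails. This takes $O(\log^2n)$ evaluations.

Sweep $x$ from $X$ to $n$, using a priority queue of these first failures. While some listed index $i$ fails on line $x$, delete it, set $\tau_i=x-1$, and recompute the first failures of its neighbors. Indices that are never deleted get $\tau_i=n$. There are $O(r)$ recomputations.

A deleted index is not alive on line $x$ or later, so the list always contains every index alive on the current line. Conversely, suppose that no listed index fails on line $x$. Let $\theta_i$ be the lowest height on that line at which $\Phi_i$ strictly exceeds the value of its predecessor in the list, with $\theta_i=0$ for the first index. By (i) and the absence of failures, the $\theta_i$ increase strictly along the list. At $(x,\theta_i)$, the values therefore increase strictly along the list up to $i$, and do not increase afterwards. So $i$ wins there. This shows that the $\tau_i$ are correct.

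It also shows that, for each $i$ with $\tau_i\ge X$, one more binary search gives a point $v_i$ on line $\tau_i$ at which $i$ wins. We store the tree of $B_{v_i}$ and an index $j_i\in W_i$ attaining $\Phi_i(v_i)$. We also store the sets $\{i:\tau_i\ge x\}$ in a persistent search tree~\cite{DSST89}.

\emph{Query.} Let $\tau_i\ge x(v)$, and put $D=B_v-B_{v_i}$. By the mirror image of Lemma~\ref{lem:diff}(a), $-D$ is quasi-convex. Find the first $j'>j_i$ with $D[j']\ne D[j_i]$. By~\eqref{eq:share} this takes $O(\log n)$ time: scan the canonical decomposition of $[j_i,n]$, comparing nodes and first entries, and descend at the first mismatch.
\begin{itemize}
\item Suppose $D[j']>D[j_i]$. Then $D[j]\le D[j_i]$ for all $j<j_i$. Each $j$ in $W_1,\dots,W_{i-1}$ is strictly worse than $j_i$ at $v_i$, and hence also at $v$. So the winner at $v$ is at least $i$.
\item Suppose $D[j']<D[j_i]$, or $j'$ does not exist. Then $D[j]\le D[j_i]$ for all $j>j_i$. No $j$ in $W_{i+1},\dots,W_r$ is better than $j_i$ at $v_i$, and hence none is better at $v$. So the winner at $v$ is at most $i$.
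\end{itemize}
A binary search with this test among the indices alive on line $x(v)$ leaves at most two of them.
\end{proof}

Call $G\subseteq\N$ \emph{closed} if it contains all leaves, and the children of each of its nodes. The \emph{frontier} of a node $\alpha$ with respect to $G$ is the set of maximal nodes of $G$ in the tree rooted at $\alpha$. Their intervals partition the interval of $\alpha$. Let $f_G(\alpha)$ be the size of the frontier. For a source $u$, let $f_G(u)$ be this value at its root. For closed sets $G\subseteq G'$, put
\[
\cost(G,G')=\sum_{\alpha\in G'\setminus G}f_G(\alpha).
\]

\begin{lemma}\label{lem:layers}
Suppose we are given closed sets $G_0\subseteq\dots\subseteq G_t=\N$, and that each node of $G_0$ can be evaluated in $O(\log n)$ time from the tree of $B_v$. Let $\Sigma=\sum_{i<t}\cost(G_i,G_{i+1})$. After $\TO(2^t(n+\Sigma))$ preprocessing, a query crossing line $X$ takes $O(2^t\log^3n)$ time, plus $O(k_q)$ for reporting.
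\end{lemma}
\begin{proof}
For $i=0,1,\dots,t-1$ in turn, give each node of $G_{i+1}\setminus G_i$ a locator for its frontier with respect to $G_i$. Such a node is evaluated by one call to its locator and at most two evaluations of nodes of $G_i$. So a node of $G_i$ is evaluated in $O(2^i\log^2n)$ time once the tree of $B_v$ is built, and Lemmas~\ref{lem:trees} and~\ref{lem:locator} give the preprocessing time.

For a query $d(u,v)$, build the tree of $B_v$, and write $A_u$ as the maximum of $O(\log n)$ source profiles. Evaluating their roots gives $d(u,v)$ and an optimal height $j$. By Lemma~\ref{lem:basic}(a), $j$ stays optimal when moved to the nearest value in $[y(u),y(v)]$. The chains for $A_u[j]$ and $B_v[j]$ from Lemma~\ref{lem:trees} then concatenate to an optimal chain.
\end{proof}

\section{Third technique: Landmarks}\label{sec:third}

In this section all weights are $1$. So each $A_u$ is an integer vector whose consecutive entries differ by $0$ or $1$.

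\subsection{The landmark lemma}

\begin{lemma}\label{lem:landmarks}
For every integer $\ell\in[1,n]$ there is a set $L_\ell\subseteq U$ of $O(n\lambda^9/\ell)$ \emph{landmarks} with the following property. For each $u\in U$, the set $\{j:A_u[j]\ge\ell\}$ is covered by $O(\lambda^4\ell^{3/4})$ intervals, and on each of them $A_z-A_u$ is constant and at most $\ell$ for some $z\in L_\ell$.
\end{lemma}
\begin{proof}
Put $s=\ell^{3/4}$ and $e=(2\lambda+1)s$. If $\ell<8\lambda^2s$, then $\ell=O(\lambda^8)$ and we can take $L_\ell=U$. So assume $\ell\ge8\lambda^2s$. In particular $e\le\ell$.

\paragraph{Step 1: Hubs.}
Call $(u,j)$ a \emph{long pair} if $u\in U$ and $A_u[j]\ge\ell$. Fix an optimal chain for each long pair. Some interval $I$ in the canonical decomposition of $(x(u),X]$ contains the columns of $\mu\ge\ell/(2\lambda)$ of the first $\ell$ points of the chain. Among these $\mu$ points, call those of rank at least $\mu/2$ \emph{eligible}.

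There are $O(n^3)$ long pairs, each with at least $\ell/(4\lambda)$ eligible points. By random sampling and a union bound, some set $H\subseteq U\cap\mP$ of $O(n\lambda^2/\ell)$ \emph{hubs} contains an eligible point of every long pair. Choose one such hub $h$ for each long pair.

For a given $I$, write $a_u(y)=d(u,(x_I,y))$ and $b_h(y)=d((x_I,y),h)$. The first function is non-decreasing and the second is non-increasing. Let $y^*$ be the height of the last chain point before the columns $I$, or $y(u)$ if there is none. Since the chain is optimal and $h$ is eligible,
\begin{equation}\label{eq:hub}
A_u[j]=d(u,h)+A_h[j],\qquad a_u(y^*)+b_h(y^*)=d(u,h)\le\ell,\qquad b_h(y^*)\ge\frac{\ell}{4\lambda}\ge2\lambda s.
\end{equation}

\paragraph{Step 2: Classes.}
Consider a source $u$ and an interval $I$ in the canonical decomposition of $(x(u),X]$. Let $\bar y$ be the largest height with $a_u(\bar y)\le\ell$. For each interval $Y=(y_1,y_2]$ in the canonical decomposition of $(y(u),\bar y]$, declare $u$ a \emph{member} of the \emph{class}
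\[
K=\bigl(I,\;Y,\;\lfloor a_u(y_1)/s\rfloor,\;\lfloor a_u(y_2)/s\rfloor\bigr).
\]
Each source is a member of at most $4\lambda^2$ classes. Each pair $(I,Y)$ has at most $(\ell/s+1)^2$ classes.

Let $a_K$ be the pointwise minimum of $a_u$ over the members $u$ of $K$. Lemma~\ref{lem:diff}(c), applied with the line $x_I$ in place of $X$, shows that every member satisfies
\begin{equation}\label{eq:class}
a_u-s\le a_K\le a_u\quad\text{on }[y_1,y_2].
\end{equation}

Let $\hat b_h=\max(0,\min(b_h,\ell))$, and let $H(I,Y)$ be the set of hubs $h$ with $x(h)\in I$ and $\hat b_h(y_1)-\hat b_h(y_2)\ge s$. A hub lies in at most $\lambda$ intervals $I$. For each of them, it qualifies for at most $\ell/s$ intervals $Y$ on each of the $\lambda$ levels. Hence
\begin{equation}\label{eq:charge}
\sum_{I,Y}|H(I,Y)|\le\lambda^2(\ell/s)\,|H|.
\end{equation}

For a class $K$ and a hub $h\in H(I,Y)$, define a vector and a number by
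\[
R_K=\max_{y_1\le y\le y_2}\bigl(a_K(y)+A_{(x_I,y)}\bigr),\qquad c_K(h)=\max_{y_1\le y\le y_2}\bigl(a_K(y)+b_h(y)\bigr).
\]
Taking $y=y_1$ shows that $c_K(h)\ge0$. By Lemma~\ref{lem:basic}(a) and~\eqref{eq:class}, every member $u$ satisfies
\begin{equation}\label{eq:sandwich}
c_K(h)+A_h\le R_K\le A_u.
\end{equation}

\paragraph{Step 3: Two families of intervals.}
We record where the inequalities in~\eqref{eq:sandwich} are nearly tight:
\[
Z_K(h)=\{j:R_K[j]\le c_K(h)+A_h[j]+e\},\qquad J_K(u)=\{j:A_u[j]\le R_K[j]+e\}.
\]
Both sets are intervals. For $Z_K(h)$, note that $R_K-A_h$ is a maximum of vectors that are quasi-convex by Lemma~\ref{lem:diff}(a). For $J_K(u)$, write
\[
A_u-R_K=\max_y\,\bigl(a_u(y)+A_{(x_I,y)}-R_K\bigr).
\]
A term with $y_1\le y\le y_2$ is everywhere at most $s\le e$, by~\eqref{eq:class}. A term with $y<y_1$ is a minimum of non-increasing vectors, by Lemma~\ref{lem:basic}(b), and so is non-increasing. Likewise a term with $y>y_2$ is non-decreasing. Thus $J_K(u)$ is an intersection of prefixes and suffixes.

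\paragraph{Step 4: Assigning long pairs to classes.}
Take a long pair $(u,j)$, with $I$, $h$ and $y^*$ as in Step~1. We have $a_u(y(h))\le d(u,h)\le\ell$, so $[y^*,y(h)]\subseteq[y(u),\bar y]$. The endpoints of the intervals $Y$ of Step~2 cut $[y^*,y(h)]$ into at most $2\lambda$ segments. Over these segments, $b_h$ falls from $b_h(y^*)\in[2\lambda s,\ell]$ to $0$. So it falls by at least $s$ on some segment.

Take the lowest such segment. Let $y'$ be its lower end, and let $K$ be the class of $u$ for the corresponding pair $(I,Y)$. We \emph{assign} $(u,j)$ to $K$. Then $h\in H(I,Y)$. Also $b_h(y')\ge b_h(y^*)-2\lambda s$ and $a_K(y')\ge a_u(y^*)-s$, so $c_K(h)\ge d(u,h)-e$. By~\eqref{eq:hub} we get $A_u[j]\le c_K(h)+A_h[j]+e$. Together with~\eqref{eq:sandwich}, this gives
\begin{equation}\label{eq:assigned}
j\in J_K(u)\cap Z_K(h).
\end{equation}

\paragraph{Step 5: Choosing the landmarks.}
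Call a canonical interval $W$ \emph{busy} for $K$ if more than $s$ hubs $h\in H(I,Y)$ have an endpoint of $Z_K(h)$ in $W$. At most $2\lambda|H(I,Y)|/s$ intervals are busy for $K$. For each class $K$ and each interval $W$ busy for $K$, choose one member $z$ with $W\subseteq J_K(z)$, if there is any. Let $L_\ell$ consist of the chosen members and all the hubs. By~\eqref{eq:charge} and the identity $\ell^3=s^4$,
\[
|L_\ell|\le|H|+\Bigl(\frac{\ell}{s}+1\Bigr)^2\cdot\frac{2\lambda}{s}\cdot\lambda^2\,\frac{\ell}{s}\,|H|=O(\lambda^3|H|)=O(n\lambda^5/\ell).
\]

\paragraph{Step 6: The cover.}
Fix a source $u$, a class $K$ of $u$, and an interval $W$ in the canonical decomposition of $J_K(u)$. For each $u$ there are $O(\lambda^3)$ such choices. By~\eqref{eq:assigned}, it suffices to cover the indices $j\in W$ with $(u,j)$ assigned to $K$ by $O(e)$ intervals of the required kind.

By Lemma~\ref{lem:diff}(a), a difference of two profiles takes each of its values on at most two intervals. So if such a difference varies by at most $2e$ on $W$, then $W$ splits into $O(e)$ intervals on which it is constant. There are three cases.
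\begin{enumerate}
\item \emph{$W$ is busy for $K$.} Since $W\subseteq J_K(u)$, a landmark $z$ was chosen for $K$ and $W$. On $W$, both $A_u$ and $A_z$ lie between $R_K$ and $R_K+e$. So $|A_z-A_u|\le e\le\ell$ on $W$.
\item \emph{$W\subseteq Z_K(h)$ for some $h\in H(I,Y)$.} Then $0\le A_u-A_h-c_K(h)\le2e$ on $W$. In particular $A_h\le A_u$, and we use the landmark $h$.
\item \emph{Neither holds.} Let $j\in W$ with $(u,j)$ assigned to $K$, and let $h$ be the hub of this pair. By~\eqref{eq:assigned}, $Z_K(h)$ meets $W$. It does not contain $W$, so it has an endpoint in $W$. As $W$ is not busy, at most $s$ hubs arise in this way. For each of them, the set $\{j:A_u[j]-A_h[j]=d(u,h)\}$ is an interval by Lemma~\ref{lem:diff}(a), and $d(u,h)\ge0$. By~\eqref{eq:hub}, these intervals cover the indices in question.
\end{enumerate}
In total we have used $O(\lambda^3e)=O(\lambda^4\ell^{3/4})$ intervals.
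\end{proof}

\subsection{A cheap layer exists}

Call a node \emph{trivial} if its consecutive differences are all $0$ or all $1$. Let $G_0$ be the closed set of trivial nodes of $\N$. Since $B_v$ falls by $0$ or $1$ at each step, a trivial node is evaluated by reading $B_v$ at the two ends of its interval.

We will use a simple counting fact. Suppose that $G$ is closed, and that an interval $J$ is covered by $r$ nodes of $G$ that belong to one tree. Then at most $r$ maximal $G$-nodes of that tree meet $J$, and each has at most $\lambda$ ancestors. Therefore
\begin{equation}\label{eq:count}
\sum f_G(\alpha)\le\lambda r,\quad\text{summed over the nodes $\alpha\notin G$ of that tree with interval inside $J$.}
\end{equation}

\begin{lemma}\label{lem:exists}
There is an absolute constant $c\ge1$ with the following property. Let $G\supseteq G_0$ be closed, and suppose that $f_G(u)\le F$ for all $u\in U$. Then some closed set $G^*\supseteq G$ satisfies
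\[
\cost(G,G^*)\le\Gamma:=c\,n\lambda^{12}\qquad\text{and}\qquad f_{G^*}(u)\le F^*:=c\,\lambda^5F^{3/4}\quad\text{for all }u\in U.
\]
\end{lemma}
\begin{proof}
We may assume $F\le n+1$. Let $\ell^*$ be the largest power of two not exceeding $\min(F,n)$. Form $G^*$ by adding two kinds of nodes to $G$:
\begin{itemize}
\item all nodes of the landmarks $z\in L_{\ell^*}$;
\item for each power of two $\ell<\ell^*$ and each $z\in L_\ell$, the nodes of $z$ whose interval lies in the prefix $\{j:A_z[j]\le3\ell\}$.
\end{itemize}
This set is closed. By~\eqref{eq:count}, each $z\in L_{\ell^*}$ costs at most $\lambda F=O(\lambda\ell^*)$. For $\ell<\ell^*$, the prefix consists of $[0,y(z)]$, where all differences are $1$, and at most $3\ell+1$ intervals where $A_z$ is constant. So it is covered by $O(\lambda\ell)$ trivial nodes, and $z$ costs $O(\lambda^2\ell)$ by~\eqref{eq:count}. Summing over all landmarks and all $\ell$ gives $O(n\lambda^{12})$.

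Now fix $u\in U$. The prefix $\{j:A_u[j]\le0\}$ is covered by $O(\lambda)$ trivial nodes. The remaining indices form the intervals $\{j:\ell\le A_u[j]<2\ell\}$ for $\ell<\ell^*$, and $\{j:A_u[j]\ge\ell^*\}$. Intersect each of these with the cover that Lemma~\ref{lem:landmarks} gives for the corresponding $\ell$. On each resulting interval, $A_z-A_u$ is constant for some $z\in L_\ell$, and $A_z\le3\ell$ if $\ell<\ell^*$. By~\eqref{eq:share}, the interval is covered by at most $2\lambda$ nodes of $u$ that lie in $G^*$. Hence $f_{G^*}(u)=O(\lambda^5\sum_\ell\ell^{3/4})=O(\lambda^5F^{3/4})$.
\end{proof}

\subsection{Finding a cheap layer deterministically}

The next proof follows the standard greedy analysis of set cover.

\begin{lemma}\label{lem:greedy}
Given $G$ and $F$ as in Lemma~\ref{lem:exists}, we can compute in $\TO(n)$ time a closed set $G'\supseteq G$ with $\cost(G,G')=O(\Gamma\lambda^3)$ and $f_{G'}(u)\le2F^*$ for all $u\in U$.
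\end{lemma}
\begin{proof}
Start with $G'=G$, and write $g=f_{G'}$. Call a source $u$ \emph{active} if $g(u)>2F^*$. Let $\Psi$ be the sum of $g(u)$ over the active sources, and let $\pop(\alpha)$ be the number of active sources whose tree contains $\alpha$. While there is an active source, \emph{select} every node $\alpha\notin G'$ with
\[
\pop(\alpha)\,(g(\alpha)-1)\ge\frac{\Psi}{4\Gamma}\,f_G(\alpha),
\]
and add the selected nodes and their descendants to $G'$. One bottom-up pass over $\N$ computes $g$ and $f_G$, and one top-down pass computes $\pop$. So an iteration takes $\TO(n)$ time.

\emph{Cost of an iteration.} Applying~\eqref{eq:count} to each active source gives $\sum_{\alpha\notin G'}\pop(\alpha)g(\alpha)\le\lambda\Psi$. So the values $f_G(\alpha)$ of the selected nodes sum to at most $4\Gamma\lambda$. By~\eqref{eq:count} again, including their descendants raises this to at most $4\Gamma\lambda^2$.

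\emph{Number of iterations.} Let $G^*$ be as in Lemma~\ref{lem:exists}. For an active source $u$, let $M(u)$ consist of the nodes that are in its frontier with respect to $G'\cup G^*$ but not in $G'$. These nodes have disjoint intervals and belong to $G^*\setminus G$. Moreover
\[
g(u)-\sum_{\alpha\in M(u)}(g(\alpha)-1)=f_{G'\cup G^*}(u)\le F^*\le g(u)/2.
\]
Thus the terms $g(\alpha)-1$, taken over all active $u$ and all $\alpha\in M(u)$, sum to at least $\Psi/2$. The nodes that are not selected contribute at most $\frac{\Psi}{4\Gamma}\cost(G,G^*)\le\Psi/4$. So the selected ones reduce $\Psi$ by at least $\Psi/4$. Initially $\Psi\le|U|(n+1)$, so there are $O(\lambda)$ iterations.
\end{proof}

\section{Putting the techniques together}\label{sec:final}

To handle arbitrary rectangles, we build a structure for the middle vertical line and recurse on the points on each side of it, replacing coordinates by ranks in each subproblem. A query descends to the first subproblem whose middle line it crosses, or to a single point. Its coordinates are translated there by binary search. This multiplies the preprocessing time by $O(\log n)$ and adds $O(\log n)$ to the query time. It remains to choose the layers in Lemma~\ref{lem:layers}.

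\subsection{2D range $\LIS$}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G_0$ be the set of trivial nodes. Put $F_0=n+1\le2^\lambda$ and $\kappa=2c\lambda^5$. Applying Lemma~\ref{lem:greedy} repeatedly gives closed sets $G_1,G_2,\dots$, each at cost $\TO(n)$, such that $f_{G_i}(u)\le F_i$ for all sources, where $F_{i+1}=\kappa F_i^{3/4}$. Solving the recurrence gives
\[
F_i=\kappa^4\,(F_0/\kappa^4)^{(3/4)^i}\le\kappa^4\,2^{\lambda(3/4)^i}.
\]
For $i=\lceil\log_{4/3}\lambda\rceil$ we have $F_i\le2\kappa^4$. Set $t=i+1$ and $G_t=\N$. By~\eqref{eq:count}, this last layer costs at most $\lambda|U|F_i=\TO(n)$.

Hence $\Sigma=\TO(n)$. Since $\log_{4/3}2<2.41$, we also have $2^t=O(\log^{2.41}n)$. Lemma~\ref{lem:layers} now gives $\TO(n)$ preprocessing and $O(\log^{5.41}n)$ query time, plus $O(k_q)$ for reporting.
\end{proof}

\subsection{Weighted 2D range $\LIS$}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
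Put $b=\lceil\lambda/t\rceil$, and let $G_i$ consist of the nodes of height at most $ib$. Then $G_0$ is the set of leaves, and $G_t=\N$. A node of $G_{i+1}$ has at most $2^b=O(n^{1/t})$ nodes in its frontier with respect to $G_i$. So $\Sigma=\TO(n^{1+1/t})$, and Lemma~\ref{lem:layers} gives the stated bounds. For $m$ queries, take $t=\lceil\sqrt{\log n}\,\rceil$.
\end{proof}

\subsection{Comparing substrings}

\begin{proof}[Proof of Corollary~\ref{cor:strings}]
We use the reduction of Hunt and Szymanski~\cite{HS77}. List the $r$ matching pairs $(i,j)$ by increasing $i$, breaking ties by decreasing $j$, and form the sequence of their $j$-values. A substring of $S$ corresponds to a range of indices in this sequence, and a substring of $T$ to a range of values. The common subsequences of the two substrings correspond to the chains in the resulting rectangle, so Theorem~\ref{thm:main} applies.

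For edit distance, let $\widehat S$ be obtained from $S$ by inserting one fixed new symbol before every letter. The unit-cost edit distance of any strings $S'$ and $T'$ equals $|S'|+|T'|-\mathrm{LCS}(\widehat{S'},\widehat{T'})$; see~\cite{Tis13}. So we apply the LCS structure to $\widehat S$ and $\widehat T$, which have $O(N)$ matching pairs.
\end{proof}

\section{Open Problems}\label{sec:open}

\begin{itemize}
\item Does the weighted problem admit $\TO(n)$ preprocessing with polylogarithmic query time? Lemma~\ref{lem:landmarks} relies on unit weights, both to find hubs and to turn a small difference between two profiles into few pieces.
\item How small can the logarithmic factors in Theorem~\ref{thm:main} be made? Improving the exponent $3/4$ in Lemma~\ref{lem:landmarks} would directly lower the query time.
\item Can exact rectangle queries be supported efficiently under insertions and deletions?
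\end{itemize}

\end{document}
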